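\documentclass[letterpaper,10pt]{article}
\usepackage[letterpaper,left=1in,right=1in,top=1.5in,bottom=1.5in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\REnd}{REnd}
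\DeclareMathOperator{\fib}{fib}

\title{Negative $K$-theory of von Neumann regular rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We show that the $K$-groups of a simple von Neumann regular algebra over a field are arbitrary in degrees $\leq -2$. Thus negative $K$-theory need not vanish for regular coherent rings, and Schlichting's conjecture fails even for abelian categories in which every exact sequence splits. The main step is a structure theorem: over a field, every stable $\infty$-category with a bounded t-structure has the nonconnective $K$-theory of such an algebra. Over an algebraically closed field, we prove that a $K$-regular algebra has the $K$-theory spectrum of a von Neumann regular algebra exactly when its $K_{-1}$ is zero.
\end{abstract}

\section{Introduction}

For any ring $R$, Bass's fundamental theorem exhibits $K_{-n}(R)$ as a direct summand of
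\[
K_0(R[t_1^{\pm1},\dots,t_n^{\pm1}]).
\]
It follows that a regular Noetherian ring has no negative $K$-groups \cite[Chapter XII]{bass}. Weibel's conjecture \cite{weibel} bounds the effect of singularities. It says that a commutative Noetherian ring of dimension $d$ has $K_{-i}=0$ for $i>d$, and that $K_{-d}$ is unchanged by adjoining variables. Kerz--Strunk--Tamme \cite{kst} proved it. Kelly--Saito--Tamme \cite{ksat} removed the Noetherian hypothesis by using the valuative dimension; compare the counterexamples of Kelly \cite{kelly}. Stapleton \cite{stapleton} proved the vanishing for $K$-theory twisted by a smooth proper connective dg-algebra. His induction starts over a point, where the perfect complexes have a bounded t-structure with Noetherian heart and a theorem of Antieau--Gepner--Heller \cite{agh} applies.

We ask what remains true over a point when the coefficients are as regular as possible but satisfy no chain condition. A ring $R$ is \emph{von Neumann regular} if every $x\in R$ can be written as $xyx$. Equivalently, every $R$-module is flat. The finitely generated projective modules then form an abelian category in which every short exact sequence splits. The commutative examples are the reduced rings of dimension zero, and they have no negative $K$-groups. For every von Neumann regular ring, $K_{-1}(R)=0$ by Schlichting \cite{schlichting}. We prove that there is no other restriction.

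\begin{theorem}\label{main}
Let $k$ be a field and let $G_0,G_2,G_3,G_4,\dots$ be abelian groups. There is a simple von Neumann regular $k$-algebra $R$ with $K_0(R)\cong G_0$ and $K_{-n}(R)\cong G_n$ for all $n\geq 2$.
\end{theorem}

Schlichting showed that $K_{-1}$ of a small abelian category vanishes, and that all negative $K$-groups vanish if the category is Noetherian. He conjectured that the last hypothesis is unnecessary. Antieau--Gepner--Heller extended both theorems, and the conjecture, to bounded t-structures. Neeman \cite{neeman} disproved the conjecture with an abelian category built from acyclic complexes of vector bundles on a singular curve. Ramzi--Sosnilo--Winges \cite{rsw} and Efimov \cite{efimov_heart} developed his construction to show that the theorem of the heart fails in negative degrees.

Neeman's example does not decide the question for rings. There the known vanishing theorems below degree $-1$ need a coherence hypothesis on polynomial extensions as well \cite{agh,bartels_lueck}. We know of no earlier example of a regular coherent ring with a nonzero negative $K$-group. The rings of Theorem \ref{main} are regular coherent of weak dimension zero. In degree $0$, countable groups were realized by Ara--Goodearl--Pardo \cite{agp}.

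The result holds at the level of twisted $K$-theory. For a dg-algebra $A$ and a commutative algebra $B$ over $k$, write $K^A(B)=K(A\otimes_k B)$.

\begin{theorem}\label{twisted}
For every dg-algebra $A$ over a field $k$ there is a simple von Neumann regular $k$-algebra $R$ with isomorphisms
\[
K^R_{n-2}(B)\cong K^A_n(B)\qquad(n\leq 0),
\]
natural in the smooth commutative $k$-algebra $B$.
\end{theorem}

In particular, the $K$-regularity half of Weibel's conjecture also fails for such coefficients (Corollary \ref{examples}). Both theorems rest on the following statement, which concerns all degrees.

\begin{theorem}\label{structure}
Let $\cC$ be a nonzero small stable $\infty$-category, linear over a field $k$, with a bounded t-structure. There are a simple von Neumann regular $k$-algebra $R$ and a $k$-linear t-exact functor $\cC\to\Perf(R)$, faithful on the hearts, such that
\[
K(\cC\otimes_k\Perf(B))\longrightarrow K(R\otimes_k B)
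\]
is an equivalence of nonconnective spectra for every smooth commutative $k$-algebra $B$.
\end{theorem}

So over a field, bounded t-structures and simple von Neumann regular rings give the same $K$-theory spectra. For instance, the $G$-theory of a nonempty Noetherian $k$-scheme is the $K$-theory of such a ring.

To prove Theorem \ref{structure} we kill one Ext class at a time. We adjoin an exceptional object and then take the quotient by an object which behaves like a simple module. These two operations cancel in $K$-theory, and the real work is to show that the quotient still has a bounded t-structure. The construction is a derived form of Bergman's universal constructions \cite{bergman}. Computing its $K$-theory by gluing and localizing follows Waldhausen \cite{waldhausen} and Land--Tamme \cite{lt_pushouts}.

Section 2 collects the tools, including two known ways of shifting $K$-theory downwards. Section 3 splits extensions and proves Theorem \ref{structure}. In Section 4 we deduce Theorems \ref{main} and \ref{twisted}, and then give a version for whole spectra (Theorem \ref{spectra}).

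\textbf{Conventions:} Throughout, $k$ is a field and tensor products are over $k$. Rings are unital. A \emph{category} is a small $k$-linear stable $\infty$-category, or equivalently a pretriangulated dg-category over $k$. Functors between categories are exact and $k$-linear. We write $\RHom(x,y)\in D(k)$ for the mapping complex and $\Hom(x,y)$ for its $\pi_0$. Gradings and t-structures are homological. For classes of objects $\mathcal X$ and $\mathcal Y$, the class $\mathcal X*\mathcal Y$ consists of the objects $e$ in a triangle $x\to e\to y$ with $x\in\mathcal X$ and $y\in\mathcal Y$. This operation is associative.

A sequence $\mathcal A\to\mathcal B\to\cC$ is \emph{exact} if the first functor is fully faithful, the composite is zero, and $\mathcal B/\mathcal A\to\cC$ is an equivalence after idempotent completion. The letter $K$ denotes nonconnective $K$-theory \cite{bgt}, which does not see idempotent completion. The letter $B$ always denotes a smooth commutative $k$-algebra.

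\section{Twisted $K$-theory}

\begin{defin}
The \emph{$K$-theory twisted by a category $\cC$} is $K^{\cC}(B)=K(\cC\otimes\Perf(B))$. A functor $\cC\to\cC'$ is a \emph{$K$-equivalence} if $K^{\cC}(B)\to K^{\cC'}(B)$ is an equivalence for all smooth $B$.
\end{defin}

As a functor of $\cC$, twisted $K$-theory commutes with filtered colimits. It takes exact sequences to fiber sequences and semiorthogonal decompositions to direct sums \cite{bgt}. It also satisfies Bass's formula (see \cite[Section 3]{stapleton})
\begin{equation}\label{bassformula}
K^{\cC}_{n-1}(B)=\operatorname{coker}\big(K_n^{\cC}(B[t])\oplus K_n^{\cC}(B[t^{-1}])\to K_n^{\cC}(B[t^{\pm1}])\big).
\end{equation}
We need two computations, one coconnective and one connective.

\begin{proposition}\label{coconnective}
Let $\Lambda$ be a dg-algebra with $\pi_j\Lambda=0$ for $j>0$ and $\pi_0\Lambda=k^r$. Then $\Perf(k^r)\to\Perf(\Lambda)$ is a $K$-equivalence.
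\end{proposition}
\begin{proof}
We use a theorem of Burklund--Levy \cite[Theorem 1.1]{burklund_levy}. Suppose $E$ is a coconnective ring spectrum, $\pi_0E$ is left regular coherent, and $\tau_{\leq-1}E$ has Tor-amplitude in $(-\infty,-1]$ as a right $\pi_0E$-module. Then $K_n(\pi_0E)\cong K_n(E)$ for $n\geq0$.

Take $E=\Lambda\otimes B$. The ring $\pi_0E=B^r$ is regular Noetherian. Since $k^r$ is semisimple, $\tau_{\leq-1}E$ is a sum of projective $B^r$-modules placed in negative degrees. This proves the claim in degrees $n\geq0$ for every smooth $B$. Descending induction with \eqref{bassformula} gives the other degrees.
\end{proof}

Call a $k$-algebra \emph{almost finite} if it has a nilpotent two-sided ideal of finite codimension. This class is closed under subalgebras, finite products and square-zero extensions.

\begin{proposition}\label{connective}
Let $\Lambda$ be a connective dg-algebra with $\pi_0\Lambda$ almost finite. Then $K_n^\Lambda(B)=0$ for $n<0$, and $K_0^\Lambda(k)\cong K_0^\Lambda(k[t])$.
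\end{proposition}
\begin{proof}
In degrees $\leq0$ we may replace $\Lambda$ by $\pi_0\Lambda$ \cite[Theorem 9.53]{bgt}, and then divide by a nilpotent ideal. So we may assume that $\Lambda$ is finite-dimensional and semisimple. Then $\Lambda\otimes B$ is an Azumaya algebra over a regular Noetherian ring. It is therefore regular Noetherian, and Bass's theorems apply.
\end{proof}

We recognize exact sequences by the next lemma. For a small dg-category $\cR$, let $h_y\in D(\cR)$ be the module represented by $y$. Given a functor $L\colon\Perf(\cR)\to\cK$ and $z\in\cK$, let $H_z$ be the module $x\mapsto\RHom(Lh_x,z)$.

\begin{lemma}\label{recognition}
Suppose the image of $L$ generates $\cK$ as a thick subcategory. Let $\cT\subset\ker L$ be a stable full subcategory. Suppose that for each $y$ the cone of $h_y\to H_{Lh_y}$ lies in the localizing subcategory generated by $\cT$. Then $\cT\to\Perf(\cR)\to\cK$ is exact.
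\end{lemma}
\begin{proof}
For perfect $m$ we have $\RHom(m,H_z)\simeq\RHom(Lm,z)$, so $H_z$ is right orthogonal to $\cT$. Hence $h_y\to H_{Lh_y}$ is the Bousfield localization away from $\cT$. By the Neeman--Thomason theorem \cite{neeman_localization}, the mapping complex from $h_x$ to $h_y$ in $\Perf(\cR)/\cT$ is $H_{Lh_y}(x)=\RHom(Lh_x,Lh_y)$.
\end{proof}

Our first shift resolves a dg-algebra by a directed category. This resolution is used by Efimov in \cite{efimov_rigidity}. What matters for us is the size of the endomorphism rings in the kernel.

\begin{proposition}\label{directed}
For every dg-algebra $A$ there is an exact sequence $\cK\to\cF\to\Perf(A)$ with the following properties.
\begin{enumerate}
\item $K^{\cF}(B)\simeq\bigoplus_{m\geq0}K(B)$, and $K^{\cF}(B)\to K^A(B)$ is zero on homotopy groups.
\item $\cK$ is nonzero and idempotent complete, and $\End(p)$ is almost finite for every $p\in\cK$.
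\end{enumerate}
\end{proposition}
\begin{proof}
Put $g=A\oplus A[1]$ and $\Lambda=\REnd_A(g)$. Let $\cR$ be the dg-category with objects $0,1,2,\dots$ whose complex of maps $m\to n$ is $\Lambda$ if $m<n$, is $k$ if $m=n$, and is $0$ if $m>n$. Composition is the product of $\Lambda$. Put $\cF=\Perf(\cR)$, and let $L\colon\cF\to\Perf(A)$ be the functor sending every $h_m$ to $g$.

The unit of $\Lambda$ gives maps $h_m\to h_{m+1}$. Let $\cK$ be the thick subcategory generated by their cones. These cones are nonzero and are killed by $L$. The colimit of the $h_m$ is $H_g$, so Lemma \ref{recognition} gives exactness.

Let $\cF_r$ be the thick subcategory generated by $h_0,\dots,h_r$, and put $\cF_{-1}=0$. We have $\REnd(h_r)=k$ and $\RHom(h_r,\cF_{r-1})=0$. So each $p\in\cF_r$ lies in a functorial triangle
\[
p'\to p\to p'',\qquad p'=V\otimes h_r,\quad V\in\Perf(k),\quad p''\in\cF_{r-1}.
\]
This semiorthogonal decomposition gives the formula for $K^{\cF}(B)$. Each summand maps to $K^A(B)$ by tensoring with $A\oplus A[1]$, and that map is zero by additivity.

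Let $f_1,f_2$ lie in the kernel of $\End(p)\to\End(p')\times\End(p'')$. Then $f_1$ factors through $p\to p''$ and $f_2$ factors through $p'\to p$, so $f_1f_2=0$. The algebra $\End(p')$ is finite-dimensional. By induction on $r$, the algebra $\End(p)$ is almost finite.
\end{proof}

The second shift is Neeman's construction \cite{neeman}, in the version for stable categories found in \cite{rsw}. We include the argument.

\begin{proposition}\label{acyclic}
Let $\cK$ be a nonzero idempotent complete category. Let $\tau_{\geq0}\cK$ be the dg-category obtained by taking connective covers of its mapping complexes, and put $\cW=\Perf(\tau_{\geq0}\cK)$. There is an exact sequence $\cT\to\cW\to\cK$ in which $\cT$ is nonzero and has a bounded t-structure.

If all endomorphism algebras in $\cK$ are almost finite, then $K_n^{\cW}(B)=0$ for $n<0$ and $K_0^{\cW}(k)\cong K_0^{\cW}(k[t])$.
\end{proposition}
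\begin{proof}
Let $L\colon\cW\to\cK$ be the functor with $Lh_y=y$, so that $h_y=\tau_{\geq0}H_y$. The heart of the standard t-structure on $D(\tau_{\geq0}\cK)$ is the category of modules over the homotopy category of $\cK$. That category has weak kernels. So its finitely presented modules are closed under kernels, cokernels and extensions. Let $\cT$ consist of the bounded complexes with finitely presented homotopy modules. It is nonzero, stable and closed under truncation, so it has a bounded t-structure.

A finitely presented module $M$ is the cokernel of $\Hom(-,x)\to\Hom(-,y)$ for some triangle $w\to x\to y$. The connective cover of $\fib(h_x\to h_y)$ is $h_w$, and its only other homotopy module is $\pi_{-1}=M$. This gives a triangle
\[
h_w\to\fib(h_x\to h_y)\to M[-1].
\]
The functor $L$ takes the first arrow to the equivalence $w\to\fib(x\to y)$. So $M$ is perfect and $LM=0$, and hence $\cT\subset\ker L$.

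The cone of $h_y\to H_y$ is $\tau_{<0}H_y$, whose homotopy modules $\Hom(-,y[n])$ are finitely presented. It is the colimit of its bounded truncations, which lie in $\cT$. Lemma \ref{recognition} gives exactness.

Finally, $\cW$ is the filtered union of the categories $\Perf(\tau_{\geq0}\REnd(x))$ for $x\in\cK$. Proposition \ref{connective} gives the last statement.
\end{proof}

\section{Splitting extensions in twisted $K$-theory}

In this section $\cC$ is a nonzero category with a bounded t-structure. We call a functor between such categories \emph{faithfully t-exact} if it is t-exact and faithful on the hearts.

\begin{defin}
A \emph{splitting datum} in $\cC$ consists of an object $Y$ and triangles
\[
X_s\to Y\xrightarrow{q_s}Z_s\qquad(1\leq s\leq r,\ \ r\geq1)
\]
such that $X_s\in\cC_{\geq0}$ and $Z_s\in\cC^\heartsuit$, and such that the composite $X_s\to Y\to Z_t$ is nonzero whenever $s\neq t$.
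\end{defin}

We will use $r=1$ to kill Ext classes and $r=2$ to kill classes in $K_0$.

\begin{proposition}\label{splitting}
For each splitting datum there are a category $\cC'$ with a bounded t-structure and a faithfully t-exact functor $F\colon\cC\to\cC'$ with the following properties.
\begin{enumerate}
\item There is a fiber sequence $K(B)^{r-1}\to K^{\cC}(B)\xrightarrow{F}K^{\cC'}(B)$. The first map is given by the classes $[Z_s]-[Z_1]$ for $2\leq s\leq r$. In particular, $F$ is a $K$-equivalence if $r=1$.
\item Each map $FX_s\to FY$ has a left inverse.
\item Suppose $r=1$ and the triangle is the split triangle $X\to X\oplus Z\to Z$, with $X$ a nonzero object of $\cC^\heartsuit$. Then there is a monomorphism $FZ\to FX$ in the heart of $\cC'$.
\end{enumerate}
\end{proposition}

We first construct $\cC'$. Let $\cP$ be the category of triples
\[
p=(V,d,\phi),\qquad V\in\Perf(k),\quad d\in\cC,\quad\phi\colon V\otimes Y\to d.
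\]
This is an oriented fiber product. Cones are computed entrywise, and the mapping complexes are
\[
\RHom(p,p')=\RHom(V,V')\times_{\RHom(V\otimes Y,d')}\RHom(d,d').
\]
Put $i(d)=(0,d,0)$ and $N_s=(k,Z_s,q_s)$. Let $\cN\subset\cP$ be the stable subcategory generated by the $N_s$. We define
\[
\cC'=\cP/\cN,\qquad Q\colon\cP\to\cC'\ \text{ the quotient functor},\qquad F=Q\circ i.
\]
Let $\phi_s\colon V\to\RHom(X_s,d)$ be adjoint to $V\otimes X_s\to V\otimes Y\to d$. The complex $\RHom(Z_s,d)$ is the fiber of $\RHom(Y,d)\to\RHom(X_s,d)$. Therefore
\begin{equation}\label{homs}
\RHom(ic,p)\simeq\RHom(c,d),\qquad\RHom(N_s,p)\simeq\fib\big(\phi_s\colon V\to\RHom(X_s,d)\big).
\end{equation}
In the second formula, the projection to $V$ sends a morphism to its first entry.

Let $\cN_{\geq0}$ and $\cN_{<0}$ be the closures under extensions of the objects $N_s[j]$ with $j\geq0$ and with $j<0$, respectively. Both contain the zero object.

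\begin{lemma}\label{simple}
We have $\pi_j\RHom(N_s,N_t)=0$ for $j>0$. The group $\Hom(N_s,N_t)$ is $k$ if $s=t$ and is $0$ otherwise. Moreover $\cN=\cN_{\geq0}*\cN_{<0}$.
\end{lemma}
\begin{proof}
The complex $\RHom(X_s,Z_t)$ has no homotopy in positive degrees. For $p=N_t$, the map $\phi_s$ picks out the composite $X_s\to Y\to Z_t$, which is zero exactly when $s=t$. The first two claims follow from \eqref{homs}.

Every object of $\cN$ lies in a product $N_{s_1}[j_1]*\dots*N_{s_m}[j_m]$. If $j<j'$, an object of $N_s[j]*N_t[j']$ is classified by a map $N_t[j']\to N_s[j+1]$. By the first two claims this map is zero or invertible. So the object is a direct sum or is zero, and the two factors can be exchanged or deleted. After finitely many such moves the shifts are in nonincreasing order.
\end{proof}

\begin{lemma}\label{comparison}
Let $c\in\cC_{\geq0}$ and $p\in\cP$. Suppose $\Hom(N_s[j],p)=0$ for all $s$ and all $j\geq0$. Then $\Hom(ic,p)\to\Hom(Fc,Qp)$ is injective. If the vanishing also holds for $j=-1$, the map is bijective.
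\end{lemma}
\begin{proof}
For $j<0$ we have $\Hom(ic,N_s[j])=\Hom(c,Z_s[j])=0$. By Lemma \ref{simple}, every map from $ic$ to an object of $\cN$ therefore factors through an object of $\cN_{\geq0}$. A map $ic\to p$ killed by $Q$ factors through an object of $\cN$, hence through one of $\cN_{\geq0}$. So it is zero.

A map $Fc\to Qp$ has the form $Q(f)Q(w)^{-1}$, where $f\colon u\to p$ and $w\colon u\to ic$, and $w$ has cone $n\in\cN$. Factor $ic\to n$ through some $n'\in\cN_{\geq0}$, and let $w'\colon u'\to ic$ be the fiber of $ic\to n'$. Then $w'=wv$ for some $v\colon u'\to u$, and our map equals $Q(fv)Q(w')^{-1}$. The obstruction to extending $fv$ along $w'$ lies in $\Hom(n'[-1],p)$. This group vanishes under the second hypothesis.
\end{proof}

Call $p=(V,d,\phi)$ \emph{reduced} if every $\phi_s$ is injective on homotopy groups.

\begin{lemma}\label{reduced}
If $p=(V,d,\phi)$ is reduced and $d\in\cC_{<0}$, then $\Hom(Fc,Qp)=0$ for all $c\in\cC_{\geq0}$.
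\end{lemma}
\begin{proof}
Since $p$ is reduced, \eqref{homs} shows that $\Hom(N_s[j],p)$ is a quotient of $\pi_{j+1}\RHom(X_s,d)$. This is zero for $j\geq-1$, because $X_s\in\cC_{\geq0}$ and $d\in\cC_{<0}$. Lemma \ref{comparison} gives $\Hom(Fc,Qp)=\Hom(c,d)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{splitting}]
\emph{The t-structure.} Let $\cC'_{<0}$ be the right orthogonal of $F(\cC_{\geq0})$ in the homotopy category. Let $\cC'_{\geq0}$ be the left orthogonal of $\cC'_{<0}$. The first class is closed under $[-1]$. The second is closed under $[1]$ and under extensions, and it contains $F(\cC_{\geq0})$. To obtain a t-structure we must show
\[
Qp\in\cC'_{\geq0}*\cC'_{<0}\qquad\text{for every }p=(V,d,\phi)\in\cP.
\]
We induct on the finite number $\dim_k\pi_*V$. Truncating the second entry gives a triangle
\[
i(\tau_{\geq0}d)\to p\to p_1=(V,\tau_{<0}d,\phi').
\]
If $p_1$ is reduced, then $Qp_1\in\cC'_{<0}$ by Lemma \ref{reduced}, and we are done. This covers the case $V=0$.

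Otherwise some nonzero $v\in\pi_jV$ is killed by some $\phi'_s$. By \eqref{homs}, $v$ is the first entry of a map $N_s[j]\to p_1$. Let $p_2$ be the cone of this map. Then $Qp_2\simeq Qp_1$. The first entry of $p_2$ is the cone of $v\colon k[j]\to V$, which has smaller dimension than $V$. By induction,
\[
Qp\in F(\cC_{\geq0})*\cC'_{\geq0}*\cC'_{<0}\subset\cC'_{\geq0}*\cC'_{<0}.
\]

Lemma \ref{reduced} with $V=0$ gives $F(\cC_{<0})\subset\cC'_{<0}$, so $F$ is t-exact. The category $\cP$ is generated under shifts and cones by $i(\cC)$ and $N_1$. So $\cC'$ is generated by $F(\cC)$, and its t-structure is bounded. For $d\in\cC^\heartsuit$ and $j\geq0$ we have
\[
\Hom(N_s[j],i(d))=\pi_{j+1}\RHom(X_s,d)=0.
\]
Lemma \ref{comparison} now shows that $F$ is faithful on the hearts.

\emph{Property 1.} The triangles $i(d)\to p\to(V,0,0)$ form a semiorthogonal decomposition of $\cP$. So the second and first entries of a triple give an equivalence
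\[
K^{\cP}(B)\simeq K^{\cC}(B)\oplus K(B),
\]
under which $i$ is the inclusion of the first summand. By Lemma \ref{simple}, Proposition \ref{coconnective} applies to $\Lambda=\REnd(N_1\oplus\dots\oplus N_r)$. Thus the objects $N_s$ give an equivalence $K(B)^r\simeq K^{\cN}(B)$. It follows that $K^{\cC'}(B)$ is the cofiber of the map
\[
K(B)^r\to K^{\cC}(B)\oplus K(B)
\]
whose $s$-th component is $([Z_s],\mathrm{id})$. Cancelling the first copy of $K(B)$ in the source against the summand $K(B)$ in the target gives the stated fiber sequence.

\emph{Property 2.} Put $e=(k,Y,\mathrm{id})$. There is a triangle $iX_s\to e\to N_s$, and its first arrow factors as $iX_s\to iY\to e$. So the composite $FX_s\to FY\to Qe$ is an equivalence.

\emph{Property 3.} Let $p=(k,X,\mathrm{pr}_X)$. Here $\phi_1$ picks out the identity of $X$, which is nonzero, so $p$ is reduced. Lemma \ref{reduced}, applied to $p[-1]$, gives $Qp\in\cC'_{\leq0}$. The triangle $iZ\to e\to p$ and the equivalence $FX\simeq Qe$ give a triangle $FZ\to FX\to Qp$. Since $Qp\in\cC'_{\leq0}$, its first arrow is a monomorphism in the heart.
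\end{proof}

We now iterate. Consider a well-ordered chain of faithfully t-exact functors. Objects, morphisms and triangles of its colimit are defined at some stage, and Hom groups in the colimit are the colimits of the Hom groups. So the images of the connective and coconnective objects define a bounded t-structure on the colimit. The functors into the colimit are faithfully t-exact, and the heart of the colimit is the colimit of the hearts. Twisted $K$-theory commutes with this colimit. Since faithfully t-exact functors preserve splitting data, we can apply Proposition \ref{splitting} to any set of splitting data in turn, by transfinite recursion.

\begin{proof}[Proof of Theorem \ref{structure}]
Let $a,b\in\cC^\heartsuit$ with $b\neq0$, let $n\geq1$, and let $\epsilon\in\Hom(a,b[n])$. The triangle
\[
b[n-1]\to Y\to a\xrightarrow{\epsilon}b[n]
\]
is a splitting datum with $r=1$. The functor attached to it is a $K$-equivalence by property 1, and it kills $\epsilon$ by property 2. If $n=1$ and $\epsilon=0$, it makes $a$ a subobject of $b$ by property 3.

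Treating all such $(a,b,n,\epsilon)$ in turn gives a faithfully t-exact $K$-equivalence $\cC=\cC_0\to\cC_1$. Repeat this with $\cC_1$, and so on, and let $\cC_\infty$ be the colimit of $\cC_0\to\cC_1\to\cC_2\to\cdots$. Then $\cC\to\cC_\infty$ is a faithfully t-exact $K$-equivalence. For $a,b\in\cC_\infty^\heartsuit$ we have:
\begin{enumerate}
\item[(a)] $\Hom(a,b[n])=0$ for all $n\neq0$;
\item[(b)] if $b\neq0$, there is a monomorphism $a\to b$.
\end{enumerate}
By (a), every short exact sequence in the heart splits.

Choose a nonzero $g\in\cC_\infty^\heartsuit$ and put $R=\End(g)$. By (a) we have $\REnd(g)\simeq R$. By (b), every object of the heart is a summand of $g$. So $\RHom(g,-)\colon\cC_\infty\to\Perf(R)$ is fully faithful, its image generates, and it sends the heart to finitely generated projective modules.

The kernel and image of any $x\in R$ are summands of $g$, so $x=xyx$ for some $y$. Thus $R$ is von Neumann regular, and $\Perf(R)$ has its standard t-structure, for which our functor is t-exact. If $x\neq0$, then $g$ is a summand of the image of $x$. So $1=yxz$ for some $y,z\in R$, and $R$ is simple.
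\end{proof}

The case $r=2$ lets us impose relations in $K_0$.

\begin{corollary}\label{killing}
Let $(\gamma_j)_{j\in J}$ be a family in $K_0(\cC)$. There are a simple von Neumann regular $k$-algebra $R$ and a functor $\cC\to\Perf(R)$ with the following properties.
\begin{enumerate}
\item It induces isomorphisms $K_0(\cC)/\langle\gamma_j\rangle\cong K_0(R)$ and $K_n(\cC)\cong K_n(R)$ for $n<0$.
\item Suppose $K_*(\cC)=M\oplus M'$ as a graded $K_*(k)$-module, where $M'$ is free on the $\gamma_j$. Then $M\to K_*(R)$ is an isomorphism.
\end{enumerate}
\end{corollary}
\begin{proof}
Since the t-structure is bounded, any $\gamma\in K_0(\cC)$ is $[Z_2]-[Z_1]$ with $Z_1,Z_2$ in the heart. After adding the same object to both, we may assume they are nonzero. The two projections from $Y=Z_1\oplus Z_2$ then form a splitting datum. Proposition \ref{splitting} gives an exact sequence
\[
\cdots\to K_n(k)\xrightarrow{\gamma}K_n(\cC)\to K_n(\cC')\to K_{n-1}(k)\xrightarrow{\gamma}\cdots.
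\]
Hence $K_0(\cC')=K_0(\cC)/\langle\gamma\rangle$, and the negative groups do not change. If multiplication by $\gamma$ is injective on $K_*(k)$, then $K_*(\cC')=K_*(\cC)/K_*(k)\gamma$. Treat the $\gamma_j$ in turn by transfinite recursion, and then apply Theorem \ref{structure}.
\end{proof}

\section{Weibel's conjecture for von Neumann regular coefficients}

We now combine the two shifts of Section 2 with Theorem \ref{structure}.

\begin{proof}[Proof of Theorem \ref{twisted}]
Propositions \ref{directed} and \ref{acyclic} give exact sequences
\begin{equation}\label{two}
\cK\to\cF\to\Perf(A),\qquad\cT\to\cW\to\cK.
\end{equation}
Let $n\leq0$. The map $K_n^{\cF}(B)\to K_n^A(B)$ is zero. The groups $K^{\cF}_{n-1}(B)$, $K^{\cW}_{n-1}(B)$ and $K^{\cW}_{n-2}(B)$ all vanish. So the boundary maps are isomorphisms
\[
K_n^A(B)\xrightarrow{\ \cong\ }K_{n-1}^{\cK}(B)\xrightarrow{\ \cong\ }K_{n-2}^{\cT}(B).
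\]
The category $\cT$ is nonzero and has a bounded t-structure. Theorem \ref{structure} gives the required $K$-equivalence $\cT\to\Perf(R)$.
\end{proof}

Below, $SA$ denotes the Karoubi--Wagoner suspension of a ring $A$. It is a $k$-algebra if $A$ is, and $K^{SA}(B)\simeq\Sigma K^A(B)$ naturally in $B$ \cite{wagoner}.

\begin{proof}[Proof of Theorem \ref{main}]
Fix an abelian group $G$. We claim that for each $m\geq0$ there is a $k$-algebra $A_m(G)$ with $K_{-m}\cong G$ and with $K_n=0$ for all other $n\leq0$. We also claim that it can be chosen nonzero and von Neumann regular when $m\neq1$.

For $m=0$, choose a surjection $\ZZ^{(I)}\to G$ with $I$ nonempty. Apply Corollary \ref{killing} to $\cC=\bigoplus_I\Perf(k)$ and to the kernel of this surjection.

Suppose $A_m(G)$ is given. Theorem \ref{twisted} provides a von Neumann regular $R$ which has $G$ in degree $-m-2$ and zero in all other degrees $\leq-2$. Also $K_{-1}(R)=0$ by \cite{schlichting}. Killing all of $K_0(R)$ by Corollary \ref{killing} produces $A_{m+2}(G)$. This settles every even $m$. Now take $A_1(G)=SA_2(G)$, and the same step settles every odd $m$.

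The direct sum of the categories $\Perf(A_m(G_m))$ for $m\neq1$ has a bounded t-structure and the prescribed $K$-groups. Apply Theorem \ref{structure} to it.
\end{proof}

\begin{corollary}\label{examples}
\begin{enumerate}
\item Over every field there is a simple von Neumann regular algebra $R$ for which $K_{-2}(R)\to K_{-2}(R[t])$ is not surjective.
\item There is a countable simple hereditary ring $R$, which is also von Neumann regular, with $K_{-2}(R)\cong\ZZ$.
\end{enumerate}
\end{corollary}
\begin{proof}
For the first statement, apply Theorem \ref{twisted} to the cusp $A=k[x^2,x^3]$. It has $\operatorname{Pic}(A)\neq\operatorname{Pic}(A[t])$, so $K_0(A)\to K_0(A[t])$ is not surjective.

For the second, apply Theorem \ref{twisted} with $k$ countable and $A=k$. Every category in the construction then has countably many isomorphism classes and countable Hom groups. So $R$ is countable. Countably generated one-sided ideals of a von Neumann regular ring are projective \cite[Chapter 2]{goodearl}, so $R$ is hereditary.
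\end{proof}

Theorem \ref{twisted} says nothing about positive degrees. Over an algebraically closed field we can realize whole spectra. Recall that a ring $A$ is \emph{$K$-regular} if $K(A)\to K(A[t_1,\dots,t_r])$ is an equivalence for all $r$. We use the same term for categories, and write $NK(\cC)$ for the cofiber of $K^{\cC}(k)\to K^{\cC}(k[t])$.

\begin{theorem}\label{spectra}
Let $k$ be algebraically closed and let $A$ be a $K$-regular $k$-algebra. There is a simple von Neumann regular $k$-algebra $R$ with $K(R)\simeq K(A)$ as spectra if and only if $K_{-1}(A)=0$.
\end{theorem}
\begin{proof}
The condition is necessary by \cite{schlichting}. Assume it holds, and form the sequences \eqref{two} for $A'=S^2A$. Both $A'$ and $\cF$ are $K$-regular, so $\cK$ is $K$-regular too.

We first show that $\cW$ is $K$-regular. Choose a $K$-equivalence $\cT\to\Perf(R_0)$ with $R_0$ von Neumann regular. Then $NK(R_0)\simeq NK(\cT)\simeq NK(\cW)$. By Proposition \ref{acyclic}, $NK_n(\cW)=0$ for $n\leq0$. For $n\geq1$, the group $NK_n(R_0)$ is the reduced $K_{n-1}$ of the category of nilpotent endomorphisms of finitely generated projective modules \cite{grayson}. This category is abelian, and each of its objects has a finite filtration with zero endomorphism on the quotients. Quillen's d\'evissage theorem \cite{quillen} gives $NK_n(R_0)=0$.

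A ring with $NK_n=0$ for all $n\in\ZZ$ is $K$-regular, by Davis \cite[Corollary 3]{davis} (see also \cite[Section 2.2]{cortinas_thom}). Hence $R_0$, $\cT$ and $\cW$ are $K$-regular. In particular, $K(\cW)$ agrees with the homotopy $K$-theory $KH(\cW)$.

Next we compute $K(\cW)$. The homotopy category of $\cK$ is idempotent complete and has almost finite endomorphism algebras. So every object is a finite sum of indecomposables with local endomorphism rings. Their residue algebras are finite-dimensional division algebras, hence equal to $k$. Let $x$ be a sum of $r$ pairwise nonisomorphic indecomposables. Then $\End(x)$ is an extension of $k^r$ by a nilpotent ideal. The theory $KH$ is unchanged by passing from a connective dg-algebra to its $\pi_0$, and by dividing by a nilpotent ideal \cite[Section 3]{lt_pullbacks}. So $KH(\tau_{\geq0}\REnd(x))\simeq K(k)^r$. Passing to the colimit, $K(\cW)$ is a free $K(k)$-module on the indecomposables of $\cK$, with generators in degree $0$.

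The composite $K(\cW)\to K(\cK)\to K(\cF)$ is therefore a map of free $K(k)$-modules generated in degree $0$. It is surjective on $\pi_0$: every object of $\cK$ comes from $\cW$, and $K_0(\cF)\to K_0(A')$ is zero. Its kernel on $\pi_0$ is a free abelian group and a direct summand. So its fiber $P$ is again a free $K(k)$-module generated in degree $0$. The two sequences \eqref{two} give a fiber sequence of $K(k)$-modules
\[
K(\cT)\to P\to\Sigma^{-1}K(A').
\]
The second map is null, because $\pi_0\Sigma^{-1}K(A')=K_{-1}(A)=0$. Thus $K(\cT)\simeq\Sigma^{-2}K(A')\oplus P$. Apply Corollary \ref{killing} to $\cT$ and a basis of $P$. For the resulting ring $R$, the composite $K(A)\simeq\Sigma^{-2}K(A')\to K(\cT)\to K(R)$ is an equivalence.
\end{proof}

\begin{rem}
Theorem \ref{structure} needs a base field. Suppose there were a faithful additive functor from finite $\ZZ/4$-modules to the finitely generated projective modules over a von Neumann regular ring. The image of $\ZZ/4$ would have a von Neumann regular endomorphism ring in which $x=2$ is central, nonzero and of square zero. This is impossible, since $x=xyx=x^2y=0$.

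Our rings are also very infinite. Every nonzero $x$ satisfies $yxz=1$ for some $y$ and $z$, and $R\oplus R$ is a direct summand of $R$. The method therefore says nothing about the negative $K$-groups of unit-regular rings or of commutative regular coherent rings, and we leave both cases open.
\end{rem}

\end{document}
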